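\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\renewcommand{\a}{\alpha}
\renewcommand{\L}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\GW}{\mathfrak W}
\newcommand{\gc}{\mathfrak c}
\newcommand{\CL}{\mathcal L}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ssupp}{sing\,supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Complete trace asymptotics]
{Complete trace asymptotics for Wiener--Hopf and Hankel-type operators
with discontinuous symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wiener--Hopf operators, Hankel operators, Widom's formula, trace formula,
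Minkowski billiards, symplectic capacity}
\subjclass[2020]{Primary 47G30; Secondary 47B35, 58J40, 37C83}

\begin{abstract}
For smooth strictly convex domains we expand, to all orders, the traces of polynomials
of multi-dimensional Wiener--Hopf and Hankel-type operators with discontinuous symbols.
The averaged trace is a series in $\a^{-1/3}$ and $\log\a$. The oscillations come from
the closed trajectories of a Minkowski billiard, and their lowest frequency is a
symplectic capacity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\L,\Om\subset\R^d$ be bounded domains, and let $a=a(\xi)$ be a smooth function.
For $\a>0$ let $W_\a(a)$ be the operator on $L^2(\R^d)$ with the kernel
\[
\Bigl(\frac{\a}{2\pi}\Bigr)^d\int_\Om e^{i\a(x-y)\cdot\xi}a(\xi)\,d\xi .
\]
Its symbol $a\chi_\Om$ jumps across $\p\Om$. A sharp cut-off in the variable $x$ produces
the \textsl{truncated Wiener--Hopf operator} and the \textsl{Hankel-type operator}
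\[
T_\a(a)=\chi_\L W_\a(a)\chi_\L,\qquad H_\a(a)=G_\a(a)+G_\a(a)^*,
\]
where $G_\a(a)=(1-\chi_\L)W_\a(a)\chi_\L$.

The basic fact about these operators is the formula
\begin{equation}\label{widom:eq}
\tr g(T_\a(a))=\a^d\,\GW_0+\a^{d-1}\log\a\ \GW_1+o(\a^{d-1}\log\a),\qquad \a\to\infty,
\end{equation}
in which $g(0)=0$ and $\GW_0,\GW_1$ are explicit integrals over $\L\times\Om$ and
$\p\L\times\p\Om$. For $d=1$, $a=1$ it is due to H.J. Landau and H. Widom \cite{LW}.
In higher dimensions it was conjectured by Widom \cite{W82} and proved by
A.V. Sobolev \cite{Sob}, who then found its counterpart for Hankel-type operators
in \cite{SobH}. The formula governs the particle number fluctuations and the entanglement
entropy of free fermions, see \cite{GK}, \cite{LSS}. Subsequent work has relaxed the
conditions on $g$, $\L$ and $\Om$; an account of the present state is given in \cite{KL}.

It is natural to ask what the remainder in \eqref{widom:eq} consists of. If the symbol has
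no jump, there is a complete expansion in integer powers of $\a$, see \cite{W85}. With a jump,
and for $d\ge2$, the literature known to us goes beyond \eqref{widom:eq} only in special cases.
A. Kulikov and M. Dam Larsen \cite{KL} computed $\tr T_\a(1)^2$ for unions of boxes and
raised the problem of further terms. They also noticed that for two intervals
oscillations appear only at the order $\a^{-2}$, and left this unexplained.
In the physics literature there are calculations of sub-leading and oscillating terms,
mostly for balls, see \cite{SLMS}, \cite{SMT}.

In this paper we describe the whole remainder when $\L$ and $\Om$ are smooth and strictly
convex and $g$ is a polynomial. The answer resembles the trace formulas for the Laplacian
in \cite{DG} and \cite{GM}. There is a non-oscillating series, which proceeds in powers of
$\a^{-1/3}$ and $\log\a$, and there are oscillating series attached to the closed trajectories
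of the Minkowski billiard defined by $\L$ and $\Om$, see Theorem \ref{main:thm}.
As a consequence, the spectra of the operators $T_\a(1)$ determine the
Ekeland--Hofer--Zehnder capacity of $\L\times\Om$, see Theorem \ref{cap:thm}.

We write the trace as an oscillatory integral over polygonal loops in the phase space.
Its critical points are highly degenerate and lie on corners of all codimensions. For analytic
boundaries, resolution of singularities would give an expansion with unspecified rational
exponents, cf. \cite{Mal}. We use instead the observation that one-forms on the phase space
lift to vector fields on the space of loops. This allows us to transfer symplectic normal
forms, in particular R.B. Melrose's theorem on glancing hypersurfaces \cite{Mel},
to the integral. The method works for $C^\infty$ boundaries and identifies the exponents.

Our estimates are not uniform in the degree of $g$. Thus the results cover all cumulants of
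the particle number, but not the entropy or the eigenvalue counting function. We do not
evaluate the higher non-oscillating coefficients.

Throughout, $\N=\{0,1,2,\dots\}$, and $C$ stands for various constants that do not depend on $\a$.

\section{Main results}

\subsection{The billiard}\label{billiard:subsect}
From now on $d\ge2$, and $\L,\Om$ are bounded convex domains whose boundaries are $C^\infty$ and
have positive definite second fundamental forms. Let $n(x)$ and $\nu(\xi)$ be the exterior unit
normals to $\p\L$ and $\p\Om$. In the phase space $\R^{2d}$ with the form
$\omega=d\xi\wedge dx$ consider the hypersurfaces
\[
X=\p\L\times\R^d,\qquad Y=\R^d\times\p\Om .
\]
The characteristics of $X$ are the lines $\{x\}\times(\xi+\R n(x))$, and those of $Y$ are
the lines $(x+\R\nu(\xi))\times\{\xi\}$. If a characteristic meets
$\overline\L\times\overline\Om$ in more than one point, the intersection is called a \textsl{chord}.
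The points of $X\cap Y$ are called \textsl{corners}. A corner is \textsl{glancing} if
$n(x)\cdot\nu(\xi)=0$.

By strict convexity, the two characteristics through a glancing corner have no other point in
$\overline\L\times\overline\Om$. Any other corner is an endpoint of exactly two chords, one in $X$
and one in $Y$, and $n\cdot\nu$ has opposite signs at the two ends of a chord. Thus the chords link
up into broken lines, which we call \textsl{trajectories}. We orient the chords in $Y$ along $\nu$
and those in $X$ along $-n$. Passage along two consecutive chords defines the \textsl{billiard map}
$b$, a symplectic transformation of the set of corners with $n\cdot\nu<0$. This is the Minkowski
billiard of \cite{GT}. If $\Om$ is a ball, it is the usual billiard in $\L$.

A fixed point of $b^k$ gives a \textsl{closed trajectory $\gamma$ with $k$ reflections}, possibly a
multiple one. Its \textsl{action} is $L(\gamma)=\oint_\gamma\xi\cdot dx$. Placing the origin inside
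$\Om$, we see that $L(\gamma)>0$. The least action
\[
\gc=\min_\gamma L(\gamma)
\]
exists, see Subsection \ref{cap:subsect}, and is known to be the Ekeland--Hofer--Zehnder capacity of
$\L\times\Om$, see \cite{AO}, \cite{ABKP}, \cite{Rud}.

The set $\Fix b^k$ is compact. Indeed, near a glancing corner $k$ consecutive chords in $Y$ point in
almost the same direction, so that they cannot close up. As in \cite{DG}, we call $\Fix b^k$
\textsl{clean} if it is a submanifold with the tangent spaces $\ker(Db^k-I)$. In this case it has
finitely many components $Z$, and the action takes a constant value $L_Z$ on each of them.

\subsection{Statements}
Let $g$ be a polynomial of degree $p$, and let $F$ be one of the functions
\begin{equation}\label{F:eq}
\begin{aligned}
F(\a)&=\tr g(T_\a(a)),&& g(0)=0,\\
F(\a)&=\tr g(H_\a(a)),&& g(0)=g'(0)=0 .
\end{aligned}
\end{equation}
Formula \eqref{loop:eq} below shows that $F(\a)=\langle u_F,e^{i\a t}\rangle$ with a uniquely defined
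compactly supported distribution $u_F$ on $\R$. In particular, $F$ extends to all real $\a$. We call
the points of $\ssupp u_F$ the \textsl{frequencies} of $F$. We also write
$\hat\phi(t)=\int e^{-i\a t}\phi(\a)\,d\a$.

\begin{thm}\label{main:thm}
Let $F$ be as in \eqref{F:eq}.
\begin{enumerate}
\item Every non-zero frequency of $F$ equals $\pm L(\gamma)$ for some closed trajectory $\gamma$ with
at most $p$ reflections.
\item There are polynomials $P_j$, $j\in\N$, with $P_1=P_2=P_4=0$, such that
\begin{equation}\label{smooth:eq}
(\phi*F)(\a)\sim\sum_{j=0}^\infty\a^{d-j/3}P_j(\log\a),\qquad\a\to\infty,
\end{equation}
whenever $\hat\phi\in C_0^\infty(-\gc,\gc)$ and $\hat\phi=1$ near zero.
\item Suppose that $\Fix b^k$ is clean for all $k\le p$. Then, as $\a\to\infty$,
\begin{equation}\label{full:eq}
\begin{split}
F(\a)\sim{}&\sum_{j=0}^\infty\a^{d-j/3}P_j(\log\a)\\
&+\sum_{k=2}^p\ \sum_{Z\subset\Fix b^k}\ \sum_\pm e^{\pm i\a L_Z}
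\sum_{j=0}^\infty\a^{\frac12\dim Z-k-j}P^\pm_{k,Z,j}(\log\a),
\end{split}
\end{equation}
where $Z$ runs over the components of $\Fix b^k$, and $P^\pm_{k,Z,j}$ are polynomials.
\end{enumerate}
\end{thm}

Here $\sim$ means that for every $N$ the terms with exponents $\ge-N$ approximate the left-hand side
up to $O(\a^{-N})$. For the operator $T_\a(a)$, comparison with \eqref{widom:eq} gives $P_0=\GW_0$ and
$P_3(t)=\GW_1t+\mathrm{const}$. The fractional powers, beginning with $\a^{d-5/3}$, can come only from
the glancing corners.

The next theorem shows that the first frequency allowed by Theorem \ref{main:thm} does occur. It needs
no assumptions on the billiard. Note that in the wave trace of the Laplacian the contributions of
different orbits may cancel, cf. \cite{KV}.

\begin{thm}\label{cap:thm}
The capacity $\gc$ is the least positive number that is a frequency of one of the functions
$\tr T_\a(1)^p$, $p=2,\dots,d+1$.
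\end{thm}

\begin{rem}
If $\Om$ is a ball, the hypothesis of part (3) holds for a generic $\L$, see \cite{PS}. It also holds
when both domains are balls, since $b$ then rotates each trajectory in its own plane, with
non-degenerate twist.
\end{rem}

\begin{rem}\label{gutz:rem}
Let $\gamma$ have exactly $p$ reflections and primitive period $p_\gamma$. Denote its corners by
$(x_j,\xi_j)$, $(x_{j+1},\xi_j)$, and suppose that $D_\gamma=|\det(Db^p-I)|\ne0$. Then the leading term
contributed by $\gamma$ to $\tr T_\a(a)^p$ at the frequency $L(\gamma)$ is
\begin{equation}\label{gutz:eq}
\frac{(-1)^pp_\gamma\,e^{i\a L(\gamma)+i\pi\varsigma/4}}{(2\pi\a)^p\sqrt{D_\gamma}}
\prod_{j=1}^p\frac{a(\xi_j)\,|n(x_j)\cdot\nu(\xi_j)|^{-\frac12}
|n(x_{j+1})\cdot\nu(\xi_j)|^{-\frac12}}{|x_{j+1}-x_j|\,|\xi_j-\xi_{j-1}|},
\end{equation}
where $\varsigma$ is the signature of the form $Q'$ in \eqref{split:eq}. So each reflection costs one
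power of $\a$. The same calculation applies for $d=1$. For intervals of lengths $l,w$ and $p=2$, $a=1$,
the frequencies $\pm lw$ give $(\pi\a lw)^{-2}\cos(\a lw)$, which accounts for the observation in \cite{KL}.
\end{rem}

\subsection{Reduction to an integral over loops}\label{loop:subsect}
Let $M=(\overline\L\times\overline\Om)^p$. We view a point $\ell=(x_1,\xi_1,\dots,x_p,\xi_p)$, with
indices modulo $p$, as a closed polygon in the phase space, and call it a \textsl{loop}. The
\textsl{edge of $x_j$} goes from the vertex $(x_j,\xi_{j-1})$ to $(x_j,\xi_j)$, and the
\textsl{edge of $\xi_j$} goes on to $(x_{j+1},\xi_j)$. Put
\[
A(\ell)=\oint_\ell\xi\cdot dx=\sum_{j=1}^p\xi_j\cdot(x_{j+1}-x_j),\qquad
I(\psi;\a)=\int_Me^{i\a A}\psi\,d\ell .
\]
Multiplying the kernels, we get
\begin{equation}\label{loop:eq}
\tr T_\a(a_p)\cdots T_\a(a_1)=\Bigl(\frac\a{2\pi}\Bigr)^{dp}I\bigl(a_1(\xi_1)\cdots a_p(\xi_p);\a\bigr).
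\end{equation}
As in \cite{SobH}, the odd powers of $H_\a$ have zero trace, and
$\tr H_\a^{2m}=2\tr(G_\a^*G_\a)^m$. Also,
$G_\a(a)^*G_\a(a)=T_\a(|a|^2)-T_\a(\bar a)T_\a(a)$. Hence both functions \eqref{F:eq} are linear
combinations of traces \eqref{loop:eq} with at most $\deg g$ factors.

A loop $\ell\in M$ is \textsl{critical} if $dA$ vanishes on the tangent space to the open face of $M$
that contains $\ell$. Since
\begin{equation}\label{grad:eq}
\nabla_{x_j}A=\xi_{j-1}-\xi_j,\qquad\nabla_{\xi_j}A=x_{j+1}-x_j,
\end{equation}
this means that each edge is either a single point or a piece of a chord. In the first case we call the
edge and its variable \textsl{short}, in the second case \textsl{long}. A long variable lies on the boundary.
The critical loops form a compact set. By Subsection \ref{billiard:subsect} they are of three kinds.
\begin{itemize}
\item \textsl{Glancing loops}: constant loops at a glancing corner.
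\item \textsl{Trivial loops}: all other constant loops, and loops that move back and forth along a
trajectory and are contractible in it. For these $A=0$.
\item \textsl{Winding loops}: loops homotopic, within a trajectory, to a closed trajectory $\gamma$
or to its reverse. For these $A=\pm L(\gamma)$.
\end{itemize}
If in the last case $\gamma$ has $k$ reflections, then the cyclic sequence of long edges switches between
$X$ and $Y$ at least $2k$ times. In particular, $k\le p$.

Let $E\subset\R$ be bounded from above and locally finite. We say that an integral depending linearly on
an amplitude $\psi$ is \textsl{of type $E$} if it has an expansion $\sum_{e\in E}\a^eP_e(\log\a)$ as
$\a\to\infty$. Here the degree of $P_e$ must be bounded independently of $\psi$. Moreover, for $\psi$
supported in a fixed compact set, each coefficient and each remainder constant must be bounded by some
$C^m$-norm of $\psi$.

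Theorem \ref{main:thm} is a consequence of the following local statement.

\begin{thm}\label{local:thm}
Let $\ell\in M$, and let $\psi$ be smooth and supported in a sufficiently small neighbourhood of $\ell$.
\begin{enumerate}
\item If $\ell$ is not critical, then $I(\psi;\a)=O(|\a|^{-\infty})$.
\item If $\ell$ is trivial, then $I(\psi;\a)$ is of type $-\N$.
\item If $\ell$ winds along a trajectory with $k$ reflections, near which $\Fix b^k$ is clean of dimension
$f$, then $\a^{dp}e^{-i\a A(\ell)}I(\psi;\a)$ is of type $f/2-k-\N$.
\item If $\ell$ is glancing, then $\a^{dp}I(\psi;\a)$ is of type
$(dp-\N)\cup(d-\frac53-\frac13\N)$.
\end{enumerate}
\end{thm}

\section{Auxiliary results}

\subsection{Two normal forms}

\begin{prop}\label{euler:prop}
Let $V$ be a smooth vector field near $0\in\R^m$ with $V(y)=y+O(|y|^2)$. Then there is a local
diffeomorphism, tangent to the identity at $0$, that transforms $V$ into $y\cdot\nabla_y$.
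\end{prop}

This is a special case of Sternberg's linearization theorem. A short proof is in \cite{BLM}, Section 2.

\begin{prop}\label{melrose:prop}
Let $\rho,\sigma$ be smooth real functions on a symplectic manifold of dimension at least four. Suppose
that at some point $d\rho$ and $d\sigma$ are linearly independent and
\begin{equation}\label{glancing:eq}
\rho=\sigma=\{\rho,\sigma\}=0,\qquad\{\rho,\{\rho,\sigma\}\}\ne0,\qquad\{\sigma,\{\sigma,\rho\}\}\ne0 .
\end{equation}
Then near this point there are symplectic coordinates $(y,\eta)$ in which the hypersurfaces $\rho=0$ and
$\sigma=0$ are given by $y_1=0$ and $\eta_1^2-y_1-\eta_2=0$.
\end{prop}

See \cite{Mel}, or \cite{Hor}, Section 21.4.

\subsection{Model integrals}
Below $K$ denotes a product of lines and closed half-lines, and all amplitudes are smooth and compactly
supported.

Suppose that a phase $A(r,y)$ on $[0,\infty)^m\times K$ satisfies $\p_{r_i}A(0,0)\ne0$ for all $i$. Write
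$A=A(0,y)+\sum r_iA_i(r,y)$, take $r_i|A_i|$ as new variables, and integrate by parts in them. For $\psi$
supported near the origin this gives
\begin{equation}\label{parts:eq}
\int e^{i\a A}\psi\,dr\,dy\sim\sum_{j=0}^\infty(i\a)^{-m-j}\int_Ke^{i\a A(0,y)}\psi_j(y)\,dy ,
\end{equation}
with smooth $\psi_j$. In the same way, stationary phase removes a non-degenerate quadratic form in $m$
separate unconstrained variables, at the price of a series in $\a^{-m/2-j}$. In both cases the remainders
are controlled by $C^l$-norms of $\psi$.

The next lemma is a simple case of the singular asymptotics lemma of \cite{BS}.

\begin{lem}\label{sal:lem}
Let $J(\psi;\beta)$ be an oscillatory integral of type $-\N$. Let $\psi_r$ be supported in a fixed compact
set, depend smoothly on $r\ge0$, and vanish for large $r$. Then for positive integers $m,w$ the integral
\[
\int_0^\infty r^{m-1}J(\psi_r;\a r^w)\,dr
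\]
is of type $(-\N)\cup\bigl(-(m+\N)/w\bigr)$.
\end{lem}

\begin{proof}
For any $N$ we can write $J(\psi_r;\beta)$ as a finite sum of terms
$c(r)\beta^{-j}(\log\beta)^k\chi_{[1,\infty)}(\beta)$, $c\in C_0^\infty[0,\infty)$, and a remainder $R$ with
$|\p_r^lR(\beta,r)|\le C_l(1+\beta)^{-N}$. A term of the sum contributes
\[
\a^{-j}\int_{\a^{-1/w}}^\infty r^{m-1-wj}\bigl(\log(\a r^w)\bigr)^kc(r)\,dr .
\]
On $[0,1]$ expand $c$ by Taylor's formula to a high order. The monomials $r^l$ are integrated explicitly,
and give $\a^{-j}$ and $\a^{-(m+l)/w}$ times polynomials in $\log\a$. In the integral of the Taylor
remainder the lower limit can be replaced by zero, with an error of arbitrarily low order.

Now expand $R(\beta,r)$ in its second argument to an order $l_0$ with $m+l_0<wN$. After the substitution
$\beta=\a r^w$ the terms $r^l$, $l<l_0$, contribute constant multiples of $\a^{-(m+l)/w}$, and the rest is
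$O(\a^{-(m+l_0)/w})$. As $N$ is arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{biaffine:lem}
Split the variables of $K$ into two groups $s,t$, and let the real polynomial $B(s,t)$ have degree at most one
in each group. If $\psi$ is supported sufficiently close to a point $y\in K$, then
$e^{-i\a B(y)}\int_Ke^{i\a B}\psi$ is of type $-\N$.
\end{lem}

\begin{proof}
We use induction on the number $m$ of the variables $s$. Move $y$ to the origin, drop the constraints that are
not active at $y$, and subtract $B(y)$. If the linear part of $B$ contains an unconstrained variable, the
integral is $O(\a^{-\infty})$. Otherwise remove the variables of the linear part by \eqref{parts:eq}. Thus we
may assume that $B$ is bilinear. If $m=0$, then $B=0$ and there is nothing to prove.

Let $m\ge1$. By a partition of unity, homogeneous of degree zero in $s$, restrict the integration to a cone
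in which $|s|\le C|s_i|$ and $s_i$ has a fixed sign. Put $s=r\hat s$ with $\hat s_i=\pm1$. The integral becomes
$\int_0^\infty r^{m-1}J(\psi_r;\a r)\,dr$, where $J$ has the phase $B(\hat s,t)$, with $m-1$ variables in the
first group. The field $t\cdot\nabla_t$ is tangent to all faces and maps this phase to itself. So the points
where the phase is non-zero are not critical, and by the induction hypothesis $J$ is of type $-\N$. It
remains to apply Lemma \ref{sal:lem} with $w=1$.
\end{proof}

\begin{lem}\label{chain:lem}
Split the variables of $K$ into groups of sizes $N_1,\dots,N_m$. Let $B$ be the sum, over the groups, of
forms $c\sum_{i=1}^{N-1}(-1)^iy_iy_{i+1}$, $c\ne0$, where $y_1,\dots,y_N$ are the variables of the group. Then
for any $\varepsilon>0$
\[
\int_Ke^{i\a B}\psi=O\bigl(\a^{\varepsilon-\sum_l\lfloor N_l/2\rfloor}\bigr).
\]
\end{lem}

\begin{proof}
Expand $\psi$ in a rapidly convergent series of products of functions of one variable. Then it suffices to
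treat one group with an amplitude $\prod\varphi_i(y_i)$, where the $\varphi_i$ have compact support and
bounded variation. Integration in $y_i$ and $y_{i+1}$ maps a function $u(y_i)$ to
\[
\iint e^{\pm i\a c\,y_{i+1}(y_i-y_{i+2})}\varphi_{i+1}(y_{i+1})\varphi_i(y_i)u(y_i)\,dy_i\,dy_{i+1}.
\]
A Fourier multiplier of bounded variation is bounded on $L^q$, $1<q<\infty$. Hence this map has norm
$O(\a^{-1})$ on $L^q$. For odd $N$ apply it $(N-1)/2$ times. For even $N$ integrate first in $y_1$. This gives
a function bounded by $C(1+\a|y_2|)^{-1}$, whose $L^q$-norm is $O(\a^{-1/q})$. Then apply the map $N/2-1$
times, and take $q$ close to $1$.
\end{proof}

\section{Proof of Theorem \ref{local:thm}}

Part (1) follows by integration by parts along the face containing $\ell$.

\subsection{Lifting one-forms to loops}
With a one-form $\lambda=\lambda_x\cdot dx+\lambda_\xi\cdot d\xi$ on the phase space we associate the vector
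field $V_\lambda$ on the space of loops whose components are
\begin{equation}\label{lift:eq}
\begin{aligned}
\delta x_j&=-\int_0^1\lambda_\xi\bigl(x_j,\ \xi_{j-1}+\tau(\xi_j-\xi_{j-1})\bigr)\,d\tau,\\
\delta\xi_j&=\int_0^1\lambda_x\bigl(x_j+\tau(x_{j+1}-x_j),\ \xi_j\bigr)\,d\tau .
\end{aligned}
\end{equation}
These are averages over the edges of the components of the field $(-\lambda_\xi,\lambda_x)$, which is dual to
$\lambda$ with respect to $\omega$. By \eqref{grad:eq},
\begin{equation}\label{VA:eq}
V_\lambda A=\sum_{\text{edges}}\int_{\text{edge}}\lambda .
\end{equation}
We may use different forms for different edges. If $x_j\in\p\L$, then the whole edge of $x_j$ lies in $X$, and
$\delta x_j$ depends only on the restriction of $\lambda$ to $X$. If this restriction vanishes on the
characteristics, i.e. $\lambda_\xi\cdot n=0$ on $X$, then $\delta x_j$ is tangent to $\p\L$. The same holds for
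$\xi_j$ and $Y$.

\subsection{Trivial and winding loops}\label{nonglancing:subsect}
Let $\ell$ be as in part (2) or (3), and let $m$ be the number of its long edges. Let $M'$ be the manifold of
loops near $\ell$ in which the $m$ long variables stay on the boundary, while the short ones vary freely in
$\R^d$. By \eqref{grad:eq} the normal derivative of $A$ in each long variable is non-zero. Hence
\eqref{parts:eq} reduces $I(\psi;\a)$ to integrals over $M'\cap M$, with the factors $\a^{-m-j}$.

\textsl{Step 1. Charts.} At each vertex $q$ of $\ell$ choose symplectic coordinates $(y,\eta,z)$,
$z\in\R^{2d-2}$, centred at $q$, in which $X=\{y=0\}$ if $q\in X$ and $Y=\{\eta=0\}$ if $q\in Y$. This is
possible at a corner as well. Indeed, take for $y$ a defining function of $X$. Its Hamilton field is transversal
to $Y$ because $n\cdot\nu\ne0$. So we can solve $\{\eta,y\}=1$ with $\eta=0$ on $Y$, and complete the system by
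Darboux's theorem. In these charts $z$ is constant on the characteristics of $X$ and $Y$.

Fix a vertex $q_0$ and go once round $\ell$. Along a short edge keep the chart. Along a long edge extend $z$,
as a function constant on characteristics, to a thin strip around this edge in $X$ or $Y$. Then make a symplectic
change of $z$ in the next chart so that it agrees with the extension. On returning to $q_0$ we get coordinates
$\Phi(z)$ in place of $z$, where $\Phi$ is a local symplectic map with $\Phi(0)=0$. Retracing a chord undoes its
effect. Therefore $\Phi$ is the identity for a trivial loop, and is conjugate to $b^{\pm k}$ for a winding one.
In both cases the fixed point set of $\Phi$ is clean. Denote its dimension by $f$, so that $f=2d-2$ for a trivial loop.

\textsl{Step 2. A scaling vector field.} In each chart let $\lambda^0$ be the contraction of $\omega$ with the
radial field $y\p_y+\eta\p_\eta+z\cdot\nabla_z$, so that $d\lambda^0=2\omega$. Its restrictions to $\{y=0\}$ and
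$\{\eta=0\}$ equal $\beta$, the analogous form in the variables $z$. We put $\lambda^0=\beta$ on the strips. Put
also $\lambda^i=dz_i$, $i=1,\dots,2d-2$, in the charts and on the strips. All these forms vanish on the
characteristics. Their lifts $V^0,V^i$ are thus vector fields on $M'$, tangent to every boundary hypersurface of
$M'\cap M$.

We claim that
\begin{equation}\label{eulerlike:eq}
V^0(\ell')=\ell'-\ell+O(|\ell'-\ell|^2),\qquad\ell'\in M'.
\end{equation}
For a short variable this is clear, since the field dual to $\lambda^0$ is radial in the chart. Let $x_j$ be long.
The maps $(x,\xi)\mapsto(x,\xi+\tau n(x))$ of $X$ preserve $z$ and act trivially on the vectors $(0,v)$. So
$\lambda^0_\xi$ is constant on the characteristics of the strip. Sliding along them, we can move each point of the
edge of $x_j$ in $\ell'$ to within $O(|\ell'-\ell|)$ of a vertex of $\ell$, and \eqref{eulerlike:eq} follows again.
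Long variables $\xi_j$ are treated in the same way.

The forms $\lambda^0-2\xi\cdot dx$ and $\lambda^i$ are closed in each chart and on each strip. Express their integrals
in \eqref{VA:eq} through primitives. The terms at all vertices cancel up to constants, except at $q_0$. Since $\ell$
is critical, we obtain
\[
V^0A=2(A-A(\ell))+w(z),\qquad V^iA=\Phi_i(z)-z_i .
\]
Here $z$ is evaluated at the vertex of the variable loop that is close to $q_0$, and $dw=\Phi^*\beta-\beta$, $w(0)=0$.

Linear symplectic maps preserve $\beta$, so $w=O(|z|^3)$. The form $\Phi^*\beta-\beta$ restricts to zero on
$\Fix\Phi$, so $w=0$ there. By cleanness, $2d-2-f$ of the functions $\Phi_i(z)-z_i$ define $\Fix\Phi$ and form a part
of a coordinate system. Hence $w=\sum c_i(z)(\Phi_i(z)-z_i)$ with smooth $c_i=O(|z|^2)$. The field
$V=V^0-\sum c_iV^i$ still satisfies \eqref{eulerlike:eq}, is tangent to the boundary hypersurfaces, and
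\[
VA=2(A-A(\ell)).
\]

Linearize $V$ by Proposition \ref{euler:prop}. In the new coordinates the smooth function $A-A(\ell)$ is homogeneous of
degree two. Therefore it coincides with its quadratic Taylor polynomial $Q$. Each boundary hypersurface is invariant
under dilations, so it coincides with its tangent hyperplane. Thus it remains to study the phase $Q$ on the tangent cone
of $M'\cap M$ at $\ell$.

\textsl{Step 3. The quadratic form.} Let $u_j,v_j$ be the variations of $x_j,\xi_j$. Then $Q$ is the sum of
$\sum v_j\cdot(u_{j+1}-u_j)$ and of one curvature term for each long variable. For a long $x_j$ with
$\xi_{j-1}-\xi_j=\tau n(x_j)$ this term is $-\frac\tau2\,u_j\cdot Dn(x_j)u_j$, and similarly for a long $\xi_j$.

Call a maximal sequence of vertices joined by short edges a \textsl{run}. All vertices of a run are at the same point $q$.
For each run choose vectors $n,\nu$ with $n\cdot\nu\ne0$, taking $n=n(x)$ if $q\in X$ and $\nu=\nu(\xi)$ if $q\in Y$.
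For the short variables of the run write
\[
u_j=u_j'+s_j\nu,\quad u_j'\perp n,\qquad v_j=v_j'+t_jn,\quad v_j'\perp\nu .
\]
For a long variable the same formula holds in both adjacent runs with $s_j=0$ or $t_j=0$, because its variation is tangential.
Each product $v\cdot u$ in $Q$ belongs to one vertex, and equals $v'\cdot u'+(n\cdot\nu)st$. Consequently
\begin{equation}\label{split:eq}
Q=Q'(u',v')+B(s,t),
\end{equation}
where $B$ is bilinear. The $2p(d-1)$ variables $u',v'$ are unconstrained. The tangent cone is described by sign conditions on
some of the $s_j,t_j$.

Let us find the kernel of $Q'$. For a short $x_j$ the equation $\nabla_{u_j'}Q'=0$ says that $v_{j-1}'=v_j'$. For a long one it says that
\[
v_{j-1}'-v_j'-\tau Dn(x_j)u_j'\in\R n(x_j).
\]
This is the linearization of the condition that the two ends of the edge lie on one characteristic. The equations for $v_j'$ are
analogous. For a constant loop the kernel thus consists of the constant sequences. Otherwise every vertex lies in $X\cup Y$, and there
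$dz$ is an isomorphism on $n^\perp\times\nu^\perp$. The equations then say that $dz(u',v')$ is propagated round the loop as in Step 1.
So the kernel is isomorphic to $\ker(D\Phi(0)-I)$. In all cases the rank of $Q'$ is $2p(d-1)-f$.

\textsl{Step 4. The integral.} Apply stationary phase to $Q'$ and Lemma \ref{biaffine:lem} to $B$. We conclude that
$e^{-i\a A(\ell)}I(\psi;\a)$ is of type $-m-p(d-1)+f/2-\N$. For $f=2d-2$ this proves part (2).

For a winding loop it remains to bound the leading exponent. There are $m$ runs, with $2p-m$ short variables in total. The edges of
the variables $x_j$ and $\xi_j$ alternate. Hence a run contains an even number of short variables exactly when it joins a long edge in
$X$ and a long edge in $Y$. Let $e\ge2k$ be the number of such runs. The form $B$ is as in Lemma \ref{chain:lem}, the groups being the
runs, and $\sum\lfloor N_l/2\rfloor=p-m+e/2$. Therefore $\a^{dp}I(\psi;\a)=O(\a^{\varkappa+\varepsilon})$ with
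\[
\varkappa=dp-m-p(d-1)+\frac f2-\Bigl(p-m+\frac e2\Bigr)=\frac{f-e}2\le\frac f2-k .
\]
This proves part (3).

In the situation of Remark \ref{gutz:rem} all edges are long and $B$ is absent. The normal integrations give the factors
$(i\a|x_{j+1}-x_j|)^{-1}$ and $(i\a|\xi_j-\xi_{j-1}|)^{-1}$. By Hill's formula, see \cite{BT}, the absolute value of the Hessian
determinant of $Q'$ is $D_\gamma$ times the product of $|n\cdot\nu|$ over the $2p$ corners. Summation over the $p_\gamma$ cyclic shifts of
the loop gives \eqref{gutz:eq}.

\subsection{Glancing loops}
The function $A$ is invariant under translations of all $x_j$, translations of all $\xi_j$, and simultaneous rotations. So we may assume
that the glancing corner is the origin, and that $\L=\{\rho<0\}$, $\Om=\{\sigma<0\}$ near it, with $\nabla\rho(0)=e_1$, $\nabla\sigma(0)=e_2$.
We denote Cartesian components by $x^{(i)},\xi^{(i)}$.

\textsl{Step 1. Deformation to a model.} We use Moser's homotopy method. Put
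\[
\rho_t=(1-t)\rho+t\bigl(x^{(1)}+(x^{(2)})^2\bigr),\qquad
\sigma_t=(1-t)\sigma+t\bigl(\xi^{(2)}+(\xi^{(1)})^2\bigr).
\]
At the origin the double brackets in \eqref{glancing:eq} equal $\p_1^2\sigma_t>0$ and $\p_2^2\rho_t>0$. Thus \eqref{glancing:eq} holds
there for every $t\in[0,1]$. We claim that near the origin there is a smooth function $h(x,\xi,t)=O(|x|^2+|\xi|^2)$ such that
\begin{equation}\label{moser:eq}
\begin{aligned}
\p_t\rho_t+\nabla_\xi h\cdot\nabla\rho_t&=0&&\text{if }\rho_t(x)=0,\\
\p_t\sigma_t-\nabla_xh\cdot\nabla\sigma_t&=0&&\text{if }\sigma_t(\xi)=0 .
\end{aligned}
\end{equation}
These equations are affine in $h$, so it suffices to solve them locally in $t$.

Add a variable $\tau$ dual to $t$, and apply Proposition \ref{melrose:prop} to $\rho_t(x)$, $\sigma_t(\xi)$ in the extended phase space. We do this near
a point of the curve $\Gamma(t)$ given by $x=\xi=0$, $\tau=0$. Let $f_i$ be the coordinate functions $\eta_2$ and $y_j,\eta_j$, $j\ge3$. Each $f_i$ Poisson
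commutes with $\rho_t$ on $\{\rho_t=0\}$ and with $\sigma_t$ on $\{\sigma_t=0\}$. The Hamilton fields of the $f_i$ form a frame of the manifold
\[
\{\rho_t=\sigma_t=\{\rho_t,\sigma_t\}=0\}=\{y_1=\eta_1=\eta_2=0\}.
\]
This manifold contains $\Gamma$, and the tangent vector $\p_t$ of $\Gamma$ is the Hamilton field of $\tau$. Hence $d\tau=\sum c_i(t)\,df_i$ at $\Gamma(t)$, with smooth $c_i$.

Since $t$ commutes with $\rho_t$ and $\sigma_t$, the function
\[
f_*=\sum_ic_i(t)\bigl(f_i-f_i(\Gamma(t))\bigr)
\]
has the same commutation properties as the $f_i$. On $\Gamma$ we have $f_*=0$ and $df_*=d\tau$. Therefore $f_*$ is a non-vanishing multiple of $\tau+h(x,\xi,t)$,
with $h=O(|x|^2+|\xi|^2)$. The bracket $\{\tau+h,\rho_t\}$ vanishes where $f_*=\rho_t=0$. It does not depend on $\tau$, so it vanishes wherever $\rho_t=0$. The same is true for
$\sigma_t$. This is \eqref{moser:eq}.

Let $V_t$ be the lift \eqref{lift:eq} of the exact form $-d_{x,\xi}h$. By \eqref{VA:eq}, $V_tA=0$. The field $V_t$ vanishes at the constant loop $0$. Averaging \eqref{moser:eq}
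over the edges shows that $\p_t+V_t$ is tangent to the hypersurfaces $\rho_t(x_j)=0$ and $\sigma_t(\xi_j)=0$. So the flow of $V_t$ from $t=0$ to $t=1$ is a local diffeomorphism that
preserves $A$ and replaces $\L,\Om$ by
\[
\L_*=\{x^{(1)}+(x^{(2)})^2<0\},\qquad\Om_*=\{\xi^{(2)}+(\xi^{(1)})^2<0\}.
\]
The components $x_j^{(i)},\xi_j^{(i)}$, $i\ge3$, are now unconstrained, and enter $A$ through a separate quadratic form of rank $2(d-2)(p-1)$. We remove them by stationary phase, getting the
factors $\a^{-(d-2)(p-1)-j}$. It remains to treat the model for $d=2$.

\textsl{Step 2. The planar model.} Let $M_*=(\overline\L_*\times\overline\Om_*)^p\subset\R^{4p}$. The dilations
\[
\delta_r:\ (x^{(1)},x^{(2)},\xi^{(1)},\xi^{(2)})\mapsto(r^2x^{(1)},rx^{(2)},r\xi^{(1)},r^2\xi^{(2)})
\]
preserve $M_*$ and multiply $A$ by $r^3$. Hence $A=0$ at all critical loops in $M_*$. The two parabolas are strictly convex, so the classification in Subsection \ref{loop:subsect} applies to
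them; the only change is that a chord may be a half-line. Closed trajectories have positive action, so there are no winding loops. The proofs of parts (1) and (2) are local and apply as well.
Thus the integral over $M_*$ is of type $-\N$ for amplitudes whose supports contain no glancing loops.

The glancing corners of the model are given by $x^{(2)}+\xi^{(1)}=0$ on $X\cap Y$. For $\theta\in\R$ consider the affine map
\begin{align*}
(x^{(1)},x^{(2)})&\mapsto(x^{(1)}-2\theta x^{(2)}-\theta^2,\ x^{(2)}+\theta),\\
(\xi^{(1)},\xi^{(2)})&\mapsto(\xi^{(1)}-\theta,\ \xi^{(2)}+2\theta\xi^{(1)}-\theta^2).
\end{align*}
Applied to all $x_j,\xi_j$, it preserves $M_*$, $A$, the measure and the set of glancing loops. It maps the slice $S=\{\ell\in M_*:x_1^{(2)}=0\}$ onto the slice $x_1^{(2)}=\theta$. Integrating first
in $\theta$, we turn an integral over $M_*$ into an integral
\[
J(\psi;\a)=\int_Se^{i\a A}\psi
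\]
with a smooth compactly supported amplitude. Conversely, multiplying $\psi$ by a function of $\theta$ with unit integral, we turn $J$ into an integral over $M_*$. The only glancing loop in $S$ is the
origin. Therefore $J$ is of type $-\N$ for amplitudes supported away from the origin.

Choose a smooth $\zeta$, compactly supported away from the origin, such that $\int_0^\infty\zeta(\delta_r^{-1}\ell)\,dr/r=1$ for $\ell\ne0$. The Jacobian of $\delta_r$ on $S$ is $r^{6p-1}$, so
\[
J(\psi;\a)=\int_0^\infty r^{6p-2}J\bigl(\zeta\cdot(\psi\circ\delta_r);\a r^3\bigr)\,dr .
\]
By Lemma \ref{sal:lem} this is of type $(-\N)\cup(\frac13-2p-\frac13\N)$. Since
\[
dp-(d-2)(p-1)+\tfrac13-2p=d-\tfrac53,
\]
part (4) follows. This completes the proof of Theorem \ref{local:thm}.

\section{Proof of Theorems \ref{main:thm} and \ref{cap:thm}}

\subsection{Proof of Theorem \ref{main:thm}}
It suffices to consider $F(\a)=\a^{dp}I(\psi;\a)$ as in \eqref{loop:eq}. Then $u_F=(i\p_t)^{dp}\mu$, where $\mu$ is the image of the measure $\psi\,d\ell$ under $A$. If the support of $\hat\phi\in C_0^\infty(\R)$
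contains no critical values of $A$, then $I(\hat\phi(A)\psi;\a)=O(|\a|^{-\infty})$ by Theorem \ref{local:thm}(1). This means that $\hat\phi\mu$ is smooth. Together with the classification of critical loops, this gives part (1).

The only critical value in $(-\gc,\gc)$ is zero. For $\phi$ as in part (2) we have
\[
(\phi*F)(\a)=\langle u_F,\hat\phi(t)e^{i\a t}\rangle=\a^{dp}I(\hat\phi(A)\psi;\a)+O(\a^{-\infty}),
\]
because the supports of the derivatives of $\hat\phi$ contain no critical values. For the same reason, a different choice of $\phi$ changes the right-hand side by $O(\a^{-\infty})$. All critical loops in the support of $\hat\phi(A)$ are
trivial or glancing. By a partition of unity and Theorem \ref{local:thm}, the right-hand side has an expansion with integer exponents and exponents $d-\frac53-\frac j3$. The trace norm of $T_\a(a)$ is $O(\a^d)$, so $F(\a)=O(\a^d)$, and all
terms with exponents above $d$ vanish. This proves \eqref{smooth:eq}.

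All critical loops in the support of the remaining amplitude $(1-\hat\phi(A))\psi$ are winding. Under the hypothesis of part (3), a partition of unity and Theorem \ref{local:thm}(3) give the second line of \eqref{full:eq}. \qed

\subsection{Proof of Theorem \ref{cap:thm}}\label{cap:subsect}
We first describe the trajectories of least action, following the idea of \cite{BB} and \cite{ABKP}. Assume that $\L$ and $\Om$ contain the origin, and let $h_\Om$ be the support function of $\Om$. For a closed polygon $x=(x_1,\dots,x_k)\in(\p\L)^k$ put
\[
\CL(x)=\sum_jh_\Om(x_{j+1}-x_j).
\]
Call $x$ \textsl{balanced} if zero lies in the convex hull of the normals $n_j=n(x_j)$. The reflection points of a closed trajectory form a balanced polygon, because $\sum(\xi_{j-1}-\xi_j)=0$. For this polygon $\CL$ equals the action.

Deleting a vertex does not increase $\CL$. By Carath\'eodory's theorem and compactness, $\CL$ attains a minimum $c>0$ on the set of all balanced polygons. Let $k\le d+1$ be the least number of vertices of a minimizer, and let $\CK$ be the compact set of minimizers with $k$ vertices.

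Let $x\in\CK$. No proper subset of its vertices is balanced. Hence the vertices are distinct, the normals span a space $E$ of dimension $k-1$, and up to a factor they satisfy exactly one relation $\sum m_jn_j=0$, with all $m_j>0$. The Gauss map of $\p\L$ is a diffeomorphism. So the polygons
near $\CK$ whose normals have rank $k-1$ form a submanifold $\CN\subset(\p\L)^k$ of codimension $d-k+1$. All of them are balanced, so that $\CL\ge c$ on $\CN$.

Differentiating the relation, we see that a vector $(u_j)$ tangent to $\CN$ at $x$ satisfies $\sum m_jDn(x_j)u_j\in E$. The translations $(w,\dots,w)$, $w\in E^\perp$, are tangent to $(\p\L)^k$. For $w\ne0$ they are not tangent to $\CN$, since $\sum m_j\,w\cdot Dn(x_j)w>0$. Thus they form a
complement to $T_x\CN$. The differential of $\CL$ vanishes on both spaces, so $x$ is a critical point of $\CL$ on $(\p\L)^k$.

With $\xi_j=\nabla h_\Om(x_{j+1}-x_j)$ this says that $\xi_{j-1}-\xi_j=\tau_jn_j$. The vector $(\tau_j)$ is proportional to $(m_j)$, and $\sum\tau_jn_j\cdot x_j=c>0$, whence $\tau_j>0$. So $x$ defines a closed trajectory with $k$ reflections, and $c=\gc$. Moreover, the Hessian of $\CL$ on the translations
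equals $-\sum\tau_j\,w\cdot Dn(x_j)w$, and so it is negative definite.

Take a tubular neighbourhood of $\CN$ whose fibres are tangent to these translations. For $y\in\CN$ close to $\CK$ the function $\CL$ has a non-degenerate maximum on the fibre over $y$. Denote this maximum by $\gc+U(y)$. Then $U$ is smooth, $U\ge\CL-\gc\ge0$, and $U=0$ exactly on $\CK$.

By Theorem \ref{main:thm}(1) there are no frequencies in $(0,\gc)$. We show that $\gc$ is a frequency of $\tr T_\a(1)^k$. Let $p=k$. By the minimality of $k$, the critical loops with $A=\gc$ are exactly the trajectories defined by the points of $\CK$, and all their edges are long. Suppose that the image of $d\ell$ under $A$ is smooth near $\gc$.
Let $\theta\ge0$ equal one near these loops and be supported close to them. Take $\hat\phi\ge0$ equal to one near $\gc$, with support so small that the support of $(1-\theta)\hat\phi(A)$ contains no critical loops. Then
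\begin{equation}\label{contra:eq}
I(\theta\hat\phi(A);\a)=O(\a^{-\infty}).
\end{equation}

In this integral, integrate by parts in the $2k$ normal variables. Then apply stationary phase in $\xi\in(\p\Om)^k$ and along the fibres over $\CN$. At each step $A$ has a maximum, and the number of variables removed is the same near all points of $\CK$. We obtain
\[
I(\theta\hat\phi(A);\a)\sim C_0\a^{-D}e^{i\a\gc}\sum_{j=0}^\infty(i\a)^{-j}\int_{\CN}e^{i\a U}\psi_j\,dy,
\]
with constants $C_0\ne0$ and $D$. The $\psi_j$ are real and compactly supported, and $\psi_0>0$ near $\CK$. Let $\mu_j$ be the image of $\psi_j\,dy$ under $U$. It is a real measure on $[0,\infty)$.

Fix an integer $N>\dim\CN$ and put $v=\sum_{j=0}^N(-1)^j\p_t^{N-j}\mu_j$. By \eqref{contra:eq}, $\langle v,e^{i\a t}\rangle=O(\a^{-1})$ as $\a\to\infty$. As $v$ is real, the same bound holds for $\a\to-\infty$. Thus $v$ is an $L^2$-function supported in $[0,\infty)$. Its $(N+1)$-fold primitive $v_*$, vanishing for $t<0$, is therefore $O(t^N)$ as $t\to+0$.

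On the other hand, for small $t$ we have $|\mu_j|([0,t])\le C\mu_0([0,t])$, since $\psi_0$ is bounded below near $\CK$. Hence
\[
v_*(t)\ge\mu_0([0,t])-\sum_{j=1}^Nt^j|\mu_j|([0,t])\ge\tfrac12\mu_0([0,t]).
\]
Since $U$ vanishes to second order on $\CK$, the right-hand side is at least $C^{-1}t^{\dim\CN/2}$. This contradiction proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{ABKP} A. Akopyan, A. Balitskiy, R. Karasev, A. Petrova,
\emph{Elementary approach to closed billiard trajectories in asymmetric normed spaces},
Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem{AO} S. Artstein-Avidan, Y. Ostrover,
\emph{Bounds for Minkowski billiard trajectories in convex bodies},
Int. Math. Res. Not. (2014); arXiv:1111.2353.

\bibitem{BB} D. Bezdek, K. Bezdek, \emph{Shortest billiard trajectories},
Geom. Dedicata \textbf{141} (2009).

\bibitem{BT} S.V. Bolotin, D.V. Treschev, \emph{Hill's formula},
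Russian Math. Surveys \textbf{65} (2010).

\bibitem{BS} J. Br\"uning, R. Seeley, \emph{Regular singular asymptotics},
Adv. Math. \textbf{58} (1985).

\bibitem{BLM} H. Bursztyn, H. Lima, E. Meinrenken,
\emph{Splitting theorems for Poisson and related structures},
J. Reine Angew. Math. \textbf{754} (2019).

\bibitem{DG} J.J. Duistermaat, V. Guillemin,
\emph{The spectrum of positive elliptic operators and periodic bicharacteristics},
Invent. Math. \textbf{29} (1975).

\bibitem{GK} D. Gioev, I. Klich,
\emph{Entanglement entropy of fermions in any dimension and the Widom conjecture},
Phys. Rev. Lett. \textbf{96} (2006).

\bibitem{GM} V. Guillemin, R.B. Melrose,
\emph{The Poisson summation formula for manifolds with boundary},
Adv. Math. \textbf{32} (1979).

\bibitem{GT} E. Gutkin, S. Tabachnikov, \emph{Billiards in Finsler and Minkowski geometries},
J. Geom. Phys. \textbf{40} (2002).

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators III},
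Springer, 1985.

\bibitem{KV} I. Koval, A. Vig, \emph{Silent orbits and cancellations in the wave trace},
arXiv:2408.09238.

\bibitem{KL} A. Kulikov, M. Dam Larsen,
\emph{Sharp estimates for eigenvalues of localization operators with applications to area laws},
arXiv:2603.23832.

\bibitem{LW} H.J. Landau, H. Widom, \emph{Eigenvalue distribution of time and frequency limiting},
J. Math. Anal. Appl. \textbf{77} (1980).

\bibitem{LSS} H. Leschke, A.V. Sobolev, W. Spitzer,
\emph{Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof},
Phys. Rev. Lett. \textbf{112} (2014).

\bibitem{Mal} B. Malgrange, \emph{Int\'egrales asymptotiques et monodromie},
Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).

\bibitem{Mel} R.B. Melrose, \emph{Equivalence of glancing hypersurfaces},
Invent. Math. \textbf{37} (1976).

\bibitem{PS} V. Petkov, L. Stoyanov,
\emph{Geometry of reflecting rays and inverse spectral problems}, Wiley, 1992.

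\bibitem{Rud} D. Rudolf,
\emph{The Minkowski billiard characterization of the EHZ-capacity of convex Lagrangian products},
J. Dynam. Differential Equations \textbf{36} (2024).

\bibitem{SLMS} N.R. Smith, P. Le Doussal, S.N. Majumdar, G. Schehr,
\emph{Counting statistics for non-interacting fermions in a $d$-dimensional potential},
arXiv:2008.01045.

\bibitem{Sob} A.V. Sobolev,
\emph{Pseudo-differential operators with discontinuous symbols: Widom's conjecture},
Mem. Amer. Math. Soc. \textbf{222} (2013), no. 1043.

\bibitem{SobH} A.V. Sobolev,
\emph{On Hankel-type operators with discontinuous symbols in higher dimensions},
Bull. London Math. Soc. \textbf{44} (2012).

\bibitem{SMT} B. Swingle, J. McMinis, N.M. Tubman,
\emph{Oscillating terms in the Renyi entropy of Fermi liquids}, arXiv:1211.0006.

\bibitem{W82} H. Widom, \emph{On a class of integral operators with discontinuous symbol},
Toeplitz centennial (Tel Aviv, 1981), Birkh\"auser, 1982.

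\bibitem{W85} H. Widom,
\emph{Asymptotic expansions for pseudodifferential operators on bounded domains},
Lecture Notes in Math. \textbf{1152}, Springer, 1985.

\end{thebibliography}

\end{document}
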